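\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\df}{\overset{\mathrm{def}}{=}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathrm{I}}
\newcommand{\sgn}{\operatorname{sgn}}
\begin{document}

\title{Critical behavior of the XY model\\ in a vanishing magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the classical XY model on $\Z^d$, $d\geq3$, at low temperature and in
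a magnetic field $h>0$. Spin-wave theory predicts that the field gives the
Goldstone mode a mass of order $\sqrt h$, whereas the lower bounds known so far
are linear in $h$. We prove the prediction: at inverse temperature $\beta$, the
decay-rate of the 2-point function is $\sqrt{h/\beta}\,(1+O(1/\beta))$, in
every direction and uniformly in $0<h\leq1$. We also obtain upper and lower
bounds of Yukawa type at all distances. Both results come from an exact
representation of the transverse 2-point function by a killed random walk among
almost constant conductances.
\end{abstract}

\section{Introduction}

When a continuous symmetry is spontaneously broken, the fluctuations of the
order parameter transverse to its mean are massless. A weak external field $h$
removes the symmetry and restores a finite correlation length, which has to
diverge again when the field is switched off. As far as this length is
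concerned, $h=0$ is thus a critical point at every temperature in the ordered
phase. Physicists agree on the exponent: the inverse correlation length, or
mass, should vanish like $\sqrt h$. This is what spin-wave theory gives for
magnets, and in particle physics the same law ties the mass of the pion to the
masses of the quarks \cite{GMOR}. Here we establish it for the XY model at low
temperature.

Let $\T=\R/2\pi\Z$. For $\Lambda\Subset\Z^d$, let $E(\Lambda)$ be the set of
nearest-neighbor edges having at least one endpoint in $\Lambda$. The XY model
in $\Lambda$, with $0$-boundary conditions, is the probability measure
\begin{equation}
\mu_\Lambda(\dd\theta)\df\frac1{Z_\Lambda}\exp\Bigl[\beta\sum_{xy\in E(\Lambda)}
\cos(\theta_x-\theta_y)+h\sum_{x\in\Lambda}\cos\theta_x\Bigr]
\prod_{x\in\Lambda}\dd\theta_x\prod_{x\notin\Lambda}\delta_0(\dd\theta_x)
\label{model}
\end{equation}
on $\T^{\Z^d}$, where $\beta,h>0$. By Ginibre's inequality \cite{Gi}, the
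expectations $\mu_\Lambda(\cos(k\cdot\theta))$, for integer vectors $k$, are
decreasing in $\Lambda$. Hence $\mu\df\lim_{\Lambda\nearrow\Z^d}\mu_\Lambda$
exists and has all the symmetries of the lattice. (It is the only translation
invariant Gibbs measure, by the Lee--Yang theorem and \cite{MMP}, but we make no
use of this.) The magnetization and the transverse 2-point function are
\[
M\df\mu(\cos\theta_0),\qquad G(x)\df\mu(\sin\theta_0\sin\theta_x).
\]
The spin-wave approximation consists in expanding the cosines in (\ref{model})
to second order. This replaces $G$ by $\beta^{-1}(-\Delta+h/\beta)^{-1}$, whose
mass is close to $\sqrt{h/\beta}$ for small $h$.

The rigorous results fall well short of this. That $G$ decays exponentially for
every $h>0$ is a consequence of the Lee--Yang theorem. Following an idea of
Penrose and Lebowitz \cite{PL}, Fr\"ohlich and Rodriguez \cite{FR} derived from
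it a lower bound on the mass which is linear in $h$. Lees and Taggi \cite{LT}
found a probabilistic proof, valid for any number of spin components, which
gives a bound of order $h^2$. In the other direction, an upper bound of order
$\sqrt h$ can be read off from reflection positivity and the infrared bound
\cite{FSS}. To show that the true rate is proportional to $\sqrt h$ is one of
the open questions raised by Newman and Wu \cite[Section 6]{NW}. More is known
at $h=0$, where the transverse correlations decay like $|x|^{2-d}$: see
\cite{BFLLS} for bounds, \cite{DW} for the asymptotics in the Villain model, and
\cite{BOC} for a multiscale expansion for soft spins. We are not aware of any
lower bound on the mass better than linear having been obtained by these or
other methods.

The aim of this paper is to close the gap. For $d\geq3$ and large $\beta$, we
show that the mass agrees with its spin-wave value up to a relative error
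$O(1/\beta)$, uniformly in $h$ (Theorem \ref{thm_mass}), and we bound $G$ from
both sides at all distances (Theorem \ref{thm_yukawa}). The uniformity is the
essential point. The temperature is fixed while $h$ tends to zero, so a region
whose size is the correlation length contains arbitrarily many vortex loops, and
there is no convexity to rely on.

Our approach is modeled on the way Bolthausen and Velenik \cite{BV} found the
mass of the free field near its depinning transition. They expand the measure as
a mixture indexed by a random set, the pinned sites. They bound the probability
that this set avoids a given region as if it were Bernoulli, even when no
stochastic domination by that Bernoulli measure holds. They then observe that an
average over paths only requires such bounds. We use the same three steps, but
the random set has to be found elsewhere, because at low temperature it is the
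stiffness of the XY model, rather than the effect of the field, that is hard to
control.

Rotation invariance provides a conserved current $j$, with a source at the
origin and a sink of strength $hG(x)$ at each site $x$. Comparing $j$ with $G$
gives a mass of order at least $h$. To reach $\sqrt h$, one has to compare it
with a \emph{gradient}, that is, to prove a form of Ohm's law (Theorem
\ref{thm_ohm}). We do so edge by edge. We fold the lattice along the hyperplane
bisecting the edge, and take half-sums $u$ and half-differences $v$ of the
angles, as in \cite{Gi,MMS}. The ratio of gradient to current then becomes a
magnetization of the field $u$, computed in the presence of an insertion in the
field $v$. This insertion has no sign and may have an exponentially small
expectation, so it cannot be treated as a perturbation. Nevertheless, a suitable
expansion yields a true probability measure on sets of ``open'' edges, along
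which $u$ is strongly coupled. The probability that a given set contains no open
edge obeys a Bernoulli bound, whatever the location of the insertion
(Proposition \ref{pro_void}). This is enough to keep $u$ ordered. For the last
step we adapt the argument of Garban and Spencer \cite{GS}, itself based on
\cite{AMMSS,BPP,MMP}. Order on independently diluted lattices was proved in
\cite{DG}, but we have no independence here.

The restriction to two spin components comes from the use of Ginibre's
variables. The restrictions on $\beta$ and $d$ are needed only to show that $u$
is ordered.

\medskip
The results are stated in Section \ref{SectResults}. Ohm's law is proved in
Section \ref{SectOhm}. From it we derive the asymptotics of the mass in Section
\ref{SectMass}, and the bounds at finite distance in Section \ref{SectYukawa}.
Appendix \ref{app_mass} deals with the existence of the mass, and Appendix
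\ref{app_paths} with the random paths that we need.

\section{Results}\label{SectResults}

We assume throughout that $d\geq3$. The letters $C,C'$ stand for positive
constants which depend on $d$ only and may change from line to line. We write
$|x|$, $|x|_1$ and $|x|_\infty$ for the Euclidean, $\ell^1$ and supremum norms.

The mass in the direction $\xi\in\mathbb S^{d-1}$ is
\begin{equation}
m(\xi)\df-\lim_{k\to\infty}\frac1k\log G([k\xi]),\label{eq_mass}
\end{equation}
where the integer part is taken in each coordinate; see Appendix \ref{app_mass}
for the existence of the limit. The corresponding rate for the Gaussian
covariance $(-\Delta+t)^{-1}$ is
\[
m^\star_t(\xi)\df\max\{a\cdot\xi:\ a\in\R^d,\ \mathcal E(a)\leq t\},\qquad
\mathcal E(a)\df2\sum_{i=1}^d(\cosh a_i-1).
\]
Our main result is the following.

\begin{theorem}\label{thm_mass}
There exist $\beta_0$ and $C$, depending only on $d$, such that for all
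$\beta\geq\beta_0$, all $h>0$ and all $\xi\in\mathbb S^{d-1}$,
\[
\Bigl(1-\frac C\beta\Bigr)\,m^\star_{h/\beta}(\xi)\leq m(\xi)\leq
\Bigl(1+\frac C\beta\Bigr)\,m^\star_{h/\beta}(\xi).
\]
In particular, for $0<h\leq1$,
\[
\Bigl|\,m(\xi)-\sqrt{h/\beta}\,\Bigr|\leq\frac{C'}\beta\,\sqrt{h/\beta}\,.
\]
\end{theorem}

The second result describes the crossover from the massless to the massive
regime.

\begin{theorem}\label{thm_yukawa}
There exists $C$ such that for all $\beta\geq\beta_0$, all $0<h\leq\beta$ and
all $x\in\Z^d$,
\[
\frac1{C\beta}\,\frac{e^{-C\sqrt{h/\beta}\,|x|}}{(1+|x|)^{d-2}}\leq G(x)\leq
\frac C\beta\,\frac{e^{-\sqrt{h/\beta}\,|x|/C}}{(1+|x|)^{d-2}}\,.
\]
\end{theorem}

\begin{remark}
1. Both theorems also hold for the full truncated 2-point function
$\mu(\cos(\theta_0-\theta_x))-M^2$, since it lies between $G(x)$ and $2G(x)$;
see (\ref{eq_long}) below.

2. Theorem \ref{thm_mass} identifies the exponent $1/2$ at fixed temperature and
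rules out logarithmic corrections. It also determines the prefactor, and shows
that the mass is isotropic, up to errors which vanish with the temperature.
\end{remark}

We turn to the mechanism behind these statements. For $x\in\Lambda$, an
integration by parts in $\theta_x$ gives the local Ward identity (see \cite{AS})
\begin{equation}
\mu_\Lambda\Bigl(\sin\theta_0\Bigl[h\sin\theta_x+\beta\sum_{y\sim x}
\sin(\theta_x-\theta_y)\Bigr]\Bigr)=\mu_\Lambda(\cos\theta_0)\,\ind(x=0).
\label{eq_wardL}
\end{equation}
In terms of the \emph{current}
\[
j(x,y)\df\beta\,\mu\bigl(\sin\theta_0\sin(\theta_x-\theta_y)\bigr)=-j(y,x),
\]
its thermodynamic limit reads
\begin{equation}
\sum_{y\sim x}j(x,y)+hG(x)=M\,\ind(x=0).\label{eq_ward}
\end{equation}
In the spin-wave approximation $j(x,y)=\beta(G(x)-G(y))$, and (\ref{eq_ward})
is a closed equation. In the true model, the convenient potential turns out to
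be not $G$ but
\[
H(x)\df\tfrac12\,\mu(\sin\theta_0\sin2\theta_x).
\]
Let us call a pair $(x,y)$ of neighbors \emph{outgoing} if $|y|_1>|x|_1$. Each
edge has exactly one outgoing orientation. The key step of the paper is the next
theorem.

\begin{theorem}\label{thm_ohm}
There exist $\beta_0$ and $C$, depending only on $d$, such that for
$\beta\geq\beta_0$ we have $\kappa\df1-C/\beta\geq1/2$, and for all $h>0$:

1. $M\geq\kappa$.

2. For all $x\in\Z^d$,
\[
0\leq\kappa MG(x)\leq H(x)\leq MG(x).
\]

3. For all outgoing pairs $(x,y)$,
\[
0\leq\kappa\,j(x,y)\leq\beta\bigl(H(x)-H(y)\bigr)\leq j(x,y).
\]
\end{theorem}

For symmetric conductances $c_{xy}$ on the edges, set
$L_cf(x)\df\sum_{y\sim x}c_{xy}(f(x)-f(y))$.

\begin{corollary}\label{cor_rw}
Let $\beta\geq\beta_0$, $h>0$ and $t\df h/(\beta M)$. There exist conductances
$c_{xy}\in[1,1/\kappa]$ and numbers $q_x\in[1,1/\kappa]$ such that
\begin{equation}
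(L_c+tq)H=\frac M\beta\,\ind(\,\cdot=0),\qquad
G(x)=\frac{q_x}\beta\,(L_c+tq)^{-1}(0,x).\label{eq_rw}
\end{equation}
Moreover, $G$ is strictly positive and summable.
\end{corollary}

\begin{proof}
The density of $\mu_\Lambda$ is a power series with nonnegative coefficients in
the variables $\cos\theta_x$ and $\sin\theta_x$, and every monomial in these
variables has a nonnegative integral. Thus
$\mu_\Lambda(\sin\theta_0\sin\theta_x)\geq0$. When (\ref{eq_wardL}) is summed
over $x\in\Lambda$, the interior edges cancel and the boundary edges give
nonnegative terms. By Fatou's lemma, $\sum_xG(x)\leq1/h$. By point 2 of the
theorem, $H$ is summable too.

Points 2 and 3 allow us to choose $q_x$ and $c_{xy}$ in $[1,1/\kappa]$ such that
\[
MG(x)=q_xH(x),\qquad j(x,y)=\beta c_{xy}\bigl(H(x)-H(y)\bigr).
\]
Then (\ref{eq_ward}) becomes the first identity in (\ref{eq_rw}). The second one
follows because $L_c+tq$ is symmetric and invertible on $\ell^2(\Z^d)$. Its
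inverse is the Green function of an irreducible killed random walk, so that
$G>0$.
\end{proof}

In other words, $hG(\,\cdot\,)/M$ is the law of the place where a random walk
dies, if it starts at $0$, jumps at the rates $c_{xy}$ and is killed at the
rates $tq_x$. We know nothing about $c$ and $q$ apart from their range, but this
will suffice.

We close this section with some questions which our method leaves open. One
expects $m(\xi)^2\sim hM/\rho$ as $h\to0$ at fixed $\beta$, where $\rho$ is the
spin stiffness. This would require more information on the conductances than
their size. The square root law should also hold in the whole ordered phase. For
that it would be enough to prove Theorem \ref{thm_ohm} with any $\kappa>0$
independent of $h$. Finally, the identity (\ref{eq_ward}) has an analogue for
any number of spin components, but we do not know how to prove Ohm's law for the
Heisenberg model.

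\section{Geometry of the open edges: Proof of Theorem \ref{thm_ohm}}
\label{SectOhm}

We use Ginibre's inequality \cite{Gi} in the following form. On a group
$\T^n\times\{\pm1\}^{n'}$, consider the nonnegative linear combinations of real
parts of characters. If the logarithm of the density of a probability measure is
such a function, then all such functions have nonnegative expectations and
nonnegative covariances. In particular, their expectations increase with the
coupling constants.

\subsection{Duplicated variables}

Let $V\Subset\Z^d$, let $a,z\in V$, and put $\HH\df\{x\in\Z^d:x_1\leq z_1\}$.
Let $E_0$ be the set of edges of $E(V)$ with both endpoints in $\HH$, and let
$E_0\subset E\subset E(V)$. We consider two fields $u,v\in\T^V$, extended by $0$
outside $V$. Integrals are with respect to the normalized Haar measure. We orient
the edges arbitrarily, and write
\[
X_e\df\cos\nabla_eu,\qquad Y_e\df\cos\nabla_ev.
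\]
Given numbers $b_x\geq0$, define
\begin{gather*}
\mathcal W\df\exp\Bigl[2\beta\sum_{e\in E}X_eY_e+\sum_{x\in V}
\bigl(2h\cos u_x\cos v_x+b_x\cos2v_x\bigr)\Bigr],\\
I(F)\df\int F\,\cos u_a\,\sin v_a\,\sin2v_z\;\mathcal W\;\dd u\,\dd v.
\end{gather*}

\begin{proposition}\label{pro_main}
There exist $\beta_0$ and $C$, depending only on $d$, such that for
$\beta\geq\beta_0$ and any choice of $h,V,E,a,z$ and $(b_x)$,
\[
0\leq\Bigl(1-\frac C\beta\Bigr)I(1)\leq I(\cos2u_z)\leq I(1).
\]
\end{proposition}

Let us first see how points 2 and 3 of the theorem follow. The map
$(u,v)\mapsto(\theta,\theta')=(u+v,u-v)$ is a surjective homomorphism, and
therefore preserves the Haar measure. We have
\[
\sin2v_z=\sin(\theta_z-\theta'_z),\qquad
\cos2u_z\,\sin2v_z=\tfrac12(\sin2\theta_z-\sin2\theta'_z).
\]
Moreover $\sin\theta_a=\cos u_a\sin v_a+\sin u_a\cos v_a$, and $\mathcal W$ is
even in $v$. If $\langle\,\cdot\,\rangle$ is the expectation for the weight
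$\mathcal W$, and $Z=\int\mathcal W$, we obtain
\begin{equation}
\frac{I(1)}Z=\bigl\langle\sin\theta_a\sin(\theta_z-\theta'_z)\bigr\rangle,\qquad
\frac{I(\cos2u_z)}Z=\tfrac12\bigl\langle\sin\theta_a
(\sin2\theta_z-\sin2\theta'_z)\bigr\rangle.\label{eq_dict}
\end{equation}

\noindent\textbf{Proof of point 2.} Take $V=\Lambda$, $E=E(\Lambda)$,
$b\equiv0$, $a=0$ and $z=x$. Then $\theta$ and $\theta'$ are independent with
law $\mu_\Lambda$, and the sines have mean zero. As $\Lambda\nearrow\Z^d$, the
two quantities in (\ref{eq_dict}) converge to $MG(x)$ and $H(x)$.

\medskip\noindent\textbf{Proof of point 3.} By symmetry, we may assume that
$y=x+e_1$ with $x_1\geq0$. Let $r$ be the reflection which exchanges $x$ and
$y$, and let $\Lambda$ be a large box invariant under $r$. Take $a=0$, $z=x$,
$V=\Lambda\cap\HH$ and $E=E_0$. Put $b_w=\beta$ if $w_1=x_1$, and $b_w=0$
otherwise. With the identification $\theta'_w=\theta_{rw}$, $w\in V$, the
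expectation $\langle\,\cdot\,\rangle$ is that of $\mu_\Lambda$: the terms
$b_w\cos2v_w$ account for the edges which cross the mirror. As
$\Lambda\nearrow\Z^d$, the two quantities in (\ref{eq_dict}) converge to
$j(x,y)/\beta$ and $H(x)-H(y)$.

\subsection{Positivity, and the cost of an insertion}

Since $e^{b\cos2v}=e^{-b}e^{2b\cos^2v}$, the weight $\mathcal W$ is a power
series with nonnegative coefficients in the variables
$\cos u_x,\sin u_x,\cos v_x,\sin v_x$. Consequently,
\begin{equation}
\int F\,\mathcal W\geq0\quad\text{for every polynomial $F$ with nonnegative
coefficients in these variables.}\label{eq_griffiths}
\end{equation}
In particular $I(1)\geq0$ and $I(1)-I(\cos2u_z)=2I(\sin^2u_z)\geq0$. Only the
middle inequality of Proposition \ref{pro_main} remains to be proved. For this we
need a larger class of weights.

Call $\psi:[-1,1]\to\R$ \emph{admissible} if it is even or odd, and if it is
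nonnegative and nondecreasing on $[0,1]$. Powers and the sign function are
admissible. Let $\mathcal P$ be the set of finite products of functions
$\cos(k\cdot u)$, $k\in\Z^V$. Let $\mathcal Q$ be the set of finite products of
functions $\psi(\cos(v_x-v_y))$, with $\psi$ admissible, $x\in V$ and
$y\in\Z^d$; the choice $y\notin V$ gives $\psi(\cos v_x)$. We call a function of
$(u,v)$ \emph{ferromagnetic} if it is the sum of a series of products
$P(u)Q(v)$, $P\in\mathcal P$, $Q\in\mathcal Q$, which has nonnegative
coefficients and converges absolutely in the supremum norm. Ferromagnetic
functions are stable under multiplication, and $\cos u_a\cos v_z\,\mathcal W$ is
one of them.

\begin{lemma}\label{lem_pos}
For $P\in\mathcal P$ and $Q\in\mathcal Q$, we have $\int P\,\dd u\geq0$ and
$\int\sin v_a\sin v_z\,Q\,\dd v\geq0$. Hence $\int\sin v_a\sin v_z\,F\geq0$ for
every ferromagnetic $F$.
\end{lemma}

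\begin{proof}
The Fourier coefficients of $P$ are nonnegative, which gives the first claim. For
the second one we use the familiar embedding of two Ising models in the XY model.
Write $\cos v_x=\epsilon_x\cos\alpha_x$ and $\sin v_x=\epsilon'_x\sin\alpha_x$,
with $\alpha_x\in[0,\pi/2]$. Given $\alpha$, the signs at the sites of $V$ are
independent and uniform. Outside $V$ we set them equal to $1$. Then
$\cos(v_x-v_y)=\sigma A+\sigma'B$, where $\sigma=\epsilon_x\epsilon_y$,
$\sigma'=\epsilon'_x\epsilon'_y$, and $A,B\geq0$ depend on $\alpha$ only. With
$\psi_\pm\df\frac12(\psi(A+B)\pm\psi(A-B))$,
\[
\psi(\sigma A+\sigma'B)=\begin{cases}
\psi_++\sigma\sigma'\psi_-&\text{if $\psi$ is even,}\\
\sigma\psi_++\sigma'\psi_-&\text{if $\psi$ is odd.}\end{cases}
\]
Admissibility gives $|\psi(A-B)|\leq\psi(A+B)$, so that $\psi_\pm\geq0$. For
fixed $\alpha$, the integrand is therefore a polynomial in the signs with
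nonnegative coefficients, and its average is nonnegative.
\end{proof}

Lemma \ref{lem_pos} shows that $I(\cos2u_z)\geq0$, so we may assume from now on
that $I(1)>0$.

The next lemma plays the role of a finite energy property. What matters is that
its constants do not depend on the rest of the integrand. By a \emph{monomial} we
mean an element of $\mathcal Q$ in which all the functions $\psi$ are powers.

\begin{lemma}\label{lem_insert}
Let $P\in\mathcal P$, let $Q$ be a monomial, and let $e\in E$. Then
\[
\int X_e^2P\,\dd u\geq\frac12\int P\,\dd u,\qquad
\int\sin v_a\sin v_z\,Y_e^2\,Q\,\dd v\geq
\frac1{16}\int\sin v_a\sin v_z\,Q\,\dd v.
\]
\end{lemma}

\begin{proof}
The first inequality follows from $X_e^2=\frac12+\frac12\cos2\nabla_eu$. For the
second one, we show that for every $x\in V$ and every monomial $Q$,
\begin{equation}
\int\sin v_a\sin v_z\,\cos^2v_x\,Q\,\dd v\geq
\frac14\int\sin v_a\sin v_z\,Q\,\dd v.\label{eq_quarter}
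\end{equation}
Put $S_w=(\cos v_w,\sin v_w)$, $\mathbf f=(1,0)$ and $\mathbf f'=(0,1)$. The
function $\sin v_a\sin v_z\,Q$ is a product of scalar products among the vectors
$S_w$, $w\in V$, and $\mathbf f,\mathbf f'$, in which $\mathbf f'$ occurs exactly
twice. We integrate it over all $v_w$ with $w\neq x$. It is homogeneous in each
$S_w$, so up to a positive factor we may replace these $S_w$ by independent
standard Gaussian vectors. By Wick's formula, the result is a nonnegative
combination of products of scalar products among $S_x,\mathbf f,\mathbf f'$,
where $\mathbf f'$ still occurs exactly twice. As $\mathbf f\cdot\mathbf f'=0$
and all three are unit vectors, it is a nonnegative combination of the functions
$\cos^nv_x$ and $\sin^2v_x\cos^nv_x$, $n\geq0$. For odd $n$ these have integral
zero, with or without an extra factor $\cos^2v_x$. For even $n$, the extra factor
multiplies their integrals by $\frac{n+1}{n+2}$ and $\frac{n+1}{n+4}$
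respectively. This proves (\ref{eq_quarter}).

If $e=xy$, then $Y_e^2-\cos^2v_x\cos^2v_y$ is a polynomial with nonnegative
coefficients in the sines and cosines, and so is $Q$. The integral can thus only
decrease when $Y_e^2$ is replaced by $\cos^2v_x\cos^2v_y$. We conclude by using
(\ref{eq_quarter}) at each endpoint of $e$ which lies in $V$.
\end{proof}

\subsection{Proof of Proposition \ref{pro_main}}

There are three steps. We first write $I$ as a mixture over sets of open edges,
and bound each term by a ferromagnetic model living on these edges. We then
estimate the probability that a given set of edges is closed. Finally we show
that this estimate forces the ferromagnetic model to be ordered.

\subsubsection{Step 1: Expansion over the open edges}

Let $\delta=1/16$, $s=2\beta\delta=\beta/8$ and $\tau_e=\sgn Y_e$, so that
$\tau_e=\pm1$ almost everywhere. For $e\in E_0$ we split
$e^{2\beta X_eY_e}=W_e^-+W_e^+$, with
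\begin{equation}
W_e^-\df e^{2\beta X_e\tau_e(|Y_e|\wedge\delta)},\qquad
W_e^+\df e^{s\tau_eX_e}\Bigl(e^{2\beta X_e\tau_e(|Y_e|-\delta)_+}-1\Bigr).
\label{eq_split}
\end{equation}
Expanding the exponentials shows that $W_e^-$ is ferromagnetic, and so is each of
the two factors of $W_e^+$.

For $O\subset E_0$, let $I_O(F)$ be the integral obtained from $I(F)$ on
replacing $e^{2\beta X_eY_e}$ by $W_e^+$ for $e\in O$, and by $W_e^-$ for
$e\in E_0\setminus O$. Then $I(F)=\sum_OI_O(F)$, and $I_O(1)\geq0$ by Lemma
\ref{lem_pos}. Therefore
\[
\nu(O)\df I_O(1)/I(1)
\]
is a probability measure on the subsets of $E_0$. We denote by $\mathcal O$ the
corresponding random set, and call its edges \emph{open} and the other edges of
$E_0$ \emph{closed}.

Let $\langle\,\cdot\,\rangle_O$ be the expectation on $\T^V\times\{\pm1\}^O$ for
the weight $\exp[s\sum_{e\in O}\eta_eX_e]$, where $\eta\in\{\pm1\}^O$. The
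marginal weight of $u$ is $\prod_{e\in O}\cosh(sX_e)$. We put
\[
\mathcal M(O)\df\langle\cos2u_z\rangle_O\geq0.
\]
The weight is unchanged when $\pi$ is added to a single angle. This is why we
work with $\cos2u_z$, and hence with $H$ rather than $G$.

\begin{lemma}\label{lem_mixture}
$I(\cos2u_z)\geq I(1)\sum_O\nu(O)\,\mathcal M(O)$.
\end{lemma}

\begin{proof}
Fix $O$. Keep the factors $e^{s\tau_eX_e}$, $e\in O$, and expand all the others.
This exhibits $I_O(F)$, for $F=F(u)$, as a series with nonnegative coefficients
of terms
\[
J(F)=\int F(u)P(u)\,\sin v_a\sin v_z\,Q(v)\prod_{e\in O}e^{s\tau_eX_e}\,
\dd u\,\dd v,\qquad P\in\mathcal P,\ Q\in\mathcal Q.
\]
For $A\subset O$, write $\eta^A=\prod_{e\in A}\eta_e$, and similarly $\tau^A$. We
insert
\[
1=\sum_\eta\ind(\tau_e=\eta_e\ \forall e\in O)
=2^{-|O|}\sum_\eta\sum_{A\subset O}\eta^A\tau^A,
\]
after having replaced $\tau_e$ by $\eta_e$ in the exponentials. With
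$Z_O=\int\prod_{e\in O}\cosh(sX_e)\,\dd u$, this gives
\[
J(F)=Z_O\sum_{A\subset O}\langle F\,P\,\eta^A\rangle_O
\int\sin v_a\sin v_z\,Q\,\tau^A\,\dd v.
\]
The last integrals are nonnegative by Lemma \ref{lem_pos}, since
$Q\tau^A\in\mathcal Q$. By Ginibre's inequality,
$\langle\cos2u_z\,P\eta^A\rangle_O\geq\mathcal M(O)\langle P\eta^A\rangle_O$.
Hence $J(\cos2u_z)\geq\mathcal M(O)J(1)$, and we sum over all terms and all $O$.
\end{proof}

\subsubsection{Step 2: Probability of closed sets}

We do not know whether $\nu$ dominates a Bernoulli measure of high density. As in
\cite{BV}, we can do without, because the following bound is all that will be
used.

\begin{proposition}\label{pro_void}
For all $\beta>0$ and all $B\subset E_0$,
\begin{equation}
\nu(\mathcal O\cap B=\emptyset)\leq\bigl(16\,e^{-\beta/6}\bigr)^{|B|}.
\label{eq_void}
\end{equation}
\end{proposition}

\begin{proof}
Summing over the states of the edges outside $B$, we see that
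$I(1)\,\nu(\mathcal O\cap B=\emptyset)$ is the integral $I(1)$ in which, for each
$e\in B$, the factor $e^{2\beta X_eY_e}$ has been replaced by
\[
W_e^-=\sum_{n\geq0}\frac{(2\beta X_e)^n}{n!}\,\tau_e^n\,(|Y_e|\wedge\delta)^n.
\]
We first return to polynomial weights. For $n\geq1$, let $\ell=\ell(n)\in\{1,2\}$
have the parity of $n$. The function
\[
y\mapsto n\,\delta^{n-\ell}\,y^\ell-(\sgn y)^n(|y|\wedge\delta)^n
\]
is admissible: it has the parity of $n$, vanishes at $0$, and has a nonnegative
derivative on $(0,\delta)$ and on $(\delta,1)$. By Lemma \ref{lem_pos}, the
integral increases when $\tau_e^n(|Y_e|\wedge\delta)^n$ is replaced by
$n\delta^{n-\ell}Y_e^\ell$. We do this for all $n\geq1$, one edge of $B$ after
the other.

After these replacements, the dependence on $v$ is through $\sin v_a\sin v_z$
and monomials only. Applying Lemma \ref{lem_insert} $(n-\ell)/2$ times, we can
replace $Y_e^\ell$ by $4^{n-\ell}Y_e^n$, and again the integral increases. The
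coefficient which has appeared satisfies
\[
n(4\delta)^{n-\ell}\leq16\,n\,4^{-n}\leq8\cdot2^{-n},
\]
and the coefficient $1$ of the term $n=0$ obeys the same final bound.

For $\mathbf n=(n_e)_{e\in B}$, let $w(\mathbf n)\geq0$ be the integral $I(1)$ in
which $e^{2\beta X_eY_e}$ is replaced by $(2\beta X_eY_e)^{n_e}/n_e!$ for each
$e\in B$. Then $\sum_{\mathbf n}w(\mathbf n)=I(1)$, and we have shown that
\begin{equation}
\nu(\mathcal O\cap B=\emptyset)\leq8^{|B|}\,\frac1{I(1)}\sum_{\mathbf n}
w(\mathbf n)\prod_{e\in B}2^{-n_e}.\label{eq_links}
\end{equation}
Fix $e\in B$ and the numbers $n_{e'}$, $e'\neq e$, and let $w_k$ be the value of
$w$ at $n_e=k$. Both parts of Lemma \ref{lem_insert} together give
\[
w_{k+2}\geq\frac{\lambda^2}{(k+1)(k+2)}\,w_k,\qquad
\lambda^2\df\frac{(2\beta)^2}{32}.
\]
Thus $w_k/(\lambda^k/k!)$ is nondecreasing along the even integers, and along the
odd integers. Since $2^{-k}$ is decreasing, Chebyshev's association inequality,
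applied to each of the two classes, yields
\[
\sum_kw_k2^{-k}\leq\max\Bigl\{\frac{\cosh(\lambda/2)}{\cosh\lambda},
\frac{\sinh(\lambda/2)}{\sinh\lambda}\Bigr\}\sum_kw_k
\leq2e^{-\lambda/2}\sum_kw_k.
\]
We use this in (\ref{eq_links}) for each edge of $B$ in turn, and note that
$\lambda/2\geq\beta/6$.
\end{proof}

\subsubsection{Step 3: Order on the open edges}

In view of Lemma \ref{lem_mixture} and Proposition \ref{pro_void}, the proof of
Proposition \ref{pro_main} is completed by the following statement.

\begin{proposition}\label{pro_order}
There exist $\beta_0$ and $C$ such that, if $\beta\geq\beta_0$ and $\nu$ is any
probability measure on the subsets of $E_0$ satisfying (\ref{eq_void}), then
\[
\sum_O\nu(O)\,\mathcal M(O)\geq1-C/\beta.
\]
\end{proposition}

We begin with a bound for fixed $O$. It is the argument of \cite{GS}, carried out
for the weight $g(\alpha)\df\cosh(s\cos\alpha)$. Let
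$\gamma\df\int g(\alpha)\cos2\alpha\,\dd\alpha/\int g$. An integration by parts
gives
\[
\int g(\alpha)\sin^2\alpha\,\dd\alpha=\frac1s\int\cos\alpha\,
\sinh(s\cos\alpha)\,\dd\alpha\leq\frac1s\int g,
\]
so that $1-16/\beta\leq\gamma\leq1$. We assume $\beta\geq32$.

\begin{lemma}\label{lem_GS}
Let $\mathsf P$ be a probability measure on self-avoiding paths which start at
$z$, use only edges of $O$, and stop when they leave $V$. Let $N$ be the number
of vertices common to two independent paths with law $\mathsf P$. Then
\[
\mathcal M(O)\geq\bigl(\mathsf E^{\otimes2}[\gamma^{-2N}]\bigr)^{-1/2}.
\]
\end{lemma}

\begin{proof}
For $\phi\in\R^O$, let $\langle\,\cdot\,\rangle^\phi$ be the expectation on
$\T^V$ for the weight $\prod_{e\in O}g(\nabla_eu-\phi_e)$. We first check the
inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP} in this setting:
\begin{equation}
\bigl|\langle e^{2iu_z}\rangle^\phi\bigr|\leq\mathcal M(O).\label{eq_MMP}
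\end{equation}
Let $u$ and $u'$ be independent, distributed according to
$\langle\,\cdot\,\rangle^0$ and $\langle\,\cdot\,\rangle^\phi$. Substitute
$u=f-f'$ and $u'=f+f'$, and put $A=\nabla_ef-\phi_e/2$ and
$A'=\nabla_ef'-\phi_e/2$. The joint weight of the edge $e$ is
\[
g(A-A')\,g(A+A')=\tfrac12\cosh(2s\cos A\cos A')+\tfrac12\cosh(2s\sin A\sin A').
\]
Furthermore, for any $\chi\in\R$,
\[
\cos2u_z-\cos(2u'_z-\chi)=2\sin(2f_z-\chi/2)\sin(2f'_z-\chi/2).
\]
After expansion, the expectation of this difference is a nonnegative combination
of integrals of the form $\int\Phi(f)\Phi(f')\,\dd f\,\dd f'\geq0$. Optimizing
over $\chi$ gives (\ref{eq_MMP}).

Now let $U$ be uniform on $\T^V$, let $(\zeta_e)_{e\in O}$ be independent of $U$
and i.i.d.\ with density proportional to $g$, and set
$\phi_e=\nabla_eU+\zeta_e$. We write $\mathbb E$ for the expectation over these
variables. By Bayes' formula, the conditional law of $U$ given $\phi$ is
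$\langle\,\cdot\,\rangle^\phi$. To a path $\omega$ with $|\omega|$ edges we
associate the numbers $\omega_e\in\{0,\pm1\}$, supported on its edges, for which
$\sum_e\omega_e\nabla_eU=U_z$. Define
\[
R\df\mathsf E\Bigl[\gamma^{-|\omega|}\,e^{2i\sum_e\omega_e\phi_e}\Bigr]
=e^{2iU_z}\,\mathsf E\Bigl[\gamma^{-|\omega|}\,e^{2i\sum_e\omega_e\zeta_e}\Bigr].
\]
This is a function of $\phi$, and $\mathbb E[Re^{-2iU_z}]=1$. In
$\mathbb E|R|^2$, an edge used by only one of the two paths contributes a factor
$1$, and a common edge contributes at most $\gamma^{-2}$ in modulus. So
$\mathbb E|R|^2\leq\mathsf E^{\otimes2}[\gamma^{-2N}]$. Finally, by
(\ref{eq_MMP}),
\[
1=\mathbb E\bigl[R\,\langle e^{-2iu_z}\rangle^\phi\bigr]\leq
\mathcal M(O)\,\bigl(\mathbb E|R|^2\bigr)^{1/2},
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_order}]
By a translation, we may take $z=0$. Let $\mathcal B\subset\HH$ be the set of
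endpoints of closed edges. If $S\subset\mathcal B$, we can select a closed edge
at each site of $S$. There are at most $(2d)^{|S|}$ possible selections, and each
contains at least $|S|/2$ distinct edges. For large $\beta$, (\ref{eq_void})
therefore gives
\[
\nu(S\subset\mathcal B)\leq p^{|S|},\qquad p\df8d\,e^{-\beta/12}.
\]
Proposition \ref{pro_paths} provides an event $\mathcal G$ with
$\nu(\mathcal G^c)\leq Cp$ and, on this event, a law $\mathsf P_{\mathcal B}$ on
paths in $\HH\setminus\mathcal B$ from $0$ to the complement of $V$, such that
$\nu(\ind(\mathcal G)\,\mathsf E_{\mathcal B}^{\otimes2}[e^{t_0N}])\leq2$. All
the edges of these paths are open.

Write $\gamma^{-2}=e^\vartheta$. For large $\beta$ we have
$\vartheta\leq C/\beta\leq t_0$, and by convexity
$e^{\vartheta N}-1\leq(\vartheta/t_0)\,e^{t_0N}$. Since
$x^{-1/2}\geq1-\frac12(x-1)$, Lemma \ref{lem_GS} shows that on $\mathcal G$
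\[
\mathcal M(\mathcal O)\geq1-\frac\vartheta{2t_0}\,
\mathsf E_{\mathcal B}^{\otimes2}[e^{t_0N}].
\]
On $\mathcal G^c$ we use $\mathcal M\geq0$. The average of $\mathcal M$ is thus
at least $1-Cp-\vartheta/t_0\geq1-C'/\beta$.
\end{proof}

\subsection{Proof of point 1}

We need a classical inequality (see \cite{Du2}), which is immediate in the
present notation. For two independent copies of $\mu_\Lambda$,
\[
\sin\theta_x-\sin\theta'_x=2\cos u_x\sin v_x,\qquad
\cos\theta_x-\cos\theta'_x=-2\sin u_x\sin v_x.
\]
The covariance of $\sin\theta_0$ and $\sin\theta_x$ therefore exceeds that of
$\cos\theta_0$ and $\cos\theta_x$ by
$2\langle\cos(u_0+u_x)\sin v_0\sin v_x\rangle$, and this is nonnegative by Lemma
\ref{lem_pos}. Together with Ginibre's inequality, we get
\begin{equation}
0\leq\mu(\cos\theta_0\cos\theta_x)-M^2\leq G(x).\label{eq_long}
\end{equation}
At $x=0$ this says that $\mu(\cos2\theta_0)\leq M^2$. Since $0\leq M\leq1$, it
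suffices to bound $\mu(\cos2\theta_0)$ from below.

Take $V=\Lambda$ and $z=0$. One passes from $\langle\,\cdot\,\rangle_{E_0}$ to
$\mu_\Lambda$ by applying an infinite positive field to the signs $\eta_e$,
raising the coupling from $s$ to $\beta$, and adding the remaining edges and the
magnetic field. By Ginibre's inequality,
$\mu_\Lambda(\cos2\theta_0)\geq\mathcal M(E_0)$. Proposition \ref{pro_order},
applied to the point mass at $E_0$, gives $\mathcal M(E_0)\geq1-C/\beta$. This
ends the proof of Theorem \ref{thm_ohm}.

\section{Asymptotics of the mass: Proof of Theorem \ref{thm_mass}}
\label{SectMass}

Recall that $t=h/(\beta M)$. We locate the set of those $a\in\R^d$ for which the
Laplace transform of $G$ is finite. Let $\psi_a(x)\df\prod_i\cosh(a_ix_i)$. By
the symmetries of $G$ and points 1 and 2 of Theorem \ref{thm_ohm},
\[
\sum_xG(x)e^{a\cdot x}=\sum_xG(x)\psi_a(x)<\infty\quad\Longleftrightarrow\quad
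\sum_xH(x)\psi_a(x)<\infty.
\]

Let $\psi$ be a positive function which does not decrease along outgoing pairs.
Assume that $\psi(0)=1$, that $\psi(y)/\psi(x)$ is bounded for $x\sim y$, and
that $\sum H\psi<\infty$. We multiply the first identity of (\ref{eq_rw}) by
$\psi$ and sum by parts, all sums being absolutely convergent:
\[
t\sum_xq_xH(x)\psi(x)=\frac M\beta+\sum_{(x,y)\text{ outgoing}}c_{xy}\,
\bigl(H(x)-H(y)\bigr)\bigl(\psi(y)-\psi(x)\bigr).
\]
By point 3 of Theorem \ref{thm_ohm}, every term of the last sum is nonnegative.
We may therefore replace $c_{xy}$ by its extreme values. When $c\equiv1$, this
sum equals $\sum H\Delta\psi$, where $\Delta=-L_1$ is the lattice Laplacian. We
obtain
\begin{equation}
t\sum H\psi\leq\frac M\beta+\frac1\kappa\sum H\Delta\psi,\qquad\qquad
\frac t\kappa\sum H\psi\geq\frac M\beta+\sum H\Delta\psi.\label{eq_test}
\end{equation}

\subsection*{Proof of the lower bound}

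Assume that $\mathcal E(a)<\kappa t$. For $n\geq1$, the bounded function
$\psi(x)=\prod_i\cosh(a_i(|x_i|\wedge n))$ satisfies the above assumptions, and
$\Delta\psi\leq\mathcal E(a)\psi$. By the first inequality in (\ref{eq_test}),
\[
\bigl(t-\mathcal E(a)/\kappa\bigr)\sum H\psi\leq M/\beta.
\]
Letting $n\to\infty$, we find that $\sum_xG(x)e^{a\cdot x}<\infty$. Hence
$m(\xi)\geq a\cdot\xi$ for all $\xi$, and taking the supremum over $a$,
\begin{equation}
m(\xi)\geq m^\star_{\kappa t}(\xi).\label{eq_lower}
\end{equation}

\subsection*{Proof of the upper bound}

By Lemma \ref{lem_exist} and (\ref{eq_lower}), $m$ extends to a norm on $\R^d$,
and $G(x)\leq e^{-m(x)}$. Let $a$ be an interior point of the dual ball
$\{a:a\cdot\xi\leq m(\xi)\ \forall\xi\}$. Then $\sum_xG(x)e^{a\cdot x}<\infty$,
and we can use the second inequality in (\ref{eq_test}) with $\psi=\psi_a$. Since
$\Delta\psi_a=\mathcal E(a)\psi_a$, it forces $\mathcal E(a)<t/\kappa$. A norm is
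the support function of its dual ball, so that
\begin{equation}
m(\xi)\leq m^\star_{t/\kappa}(\xi).\label{eq_upper}
\end{equation}

\medskip
The function $\mathcal E$ is convex and vanishes at $0$. Therefore
$m^\star_{\varrho t'}\geq\varrho\,m^\star_{t'}$ for all $t'>0$ and
$0<\varrho\leq1$. As $\kappa\leq M\leq1$, the bounds (\ref{eq_lower}) and
(\ref{eq_upper}) give
\[
\kappa\,m^\star_{h/\beta}\leq m\leq\kappa^{-2}\,m^\star_{h/\beta},
\]
which is the first assertion of the theorem. We have $\mathcal E(a)\geq|a|^2$,
and $\mathcal E(a)\leq|a|^2(1+|a|^2)$ for $|a|\leq1$. Hence
$\sqrt{t'/(1+t')}\leq m^\star_{t'}(\xi)\leq\sqrt{t'}$ for $t'\leq1$ and
$|\xi|=1$. The second assertion follows on taking $t'=h/\beta\leq1/\beta$.

\section{Bounds at finite distance: Proof of Theorem \ref{thm_yukawa}}
\label{SectYukawa}

The Green function of a killed walk decreases when the killing rates increase.
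Since $\kappa\geq1/2$, Corollary \ref{cor_rw} gives
\[
(L_c+2t)^{-1}(0,x)\leq\beta G(x)\leq2\,(L_c+t)^{-1}(0,x),
\]
where $h/\beta\leq t\leq2h/\beta\leq2$. It is thus enough to estimate
$(L_c+t')^{-1}(0,x)$ for $0<t'\leq4$.

Write $L_c=8d(1-\Pi)$. Then $\Pi$ is a symmetric Markov kernel, with
$\Pi(x,x)\geq1/2$ and $1/(8d)\leq\Pi(x,y)\leq1/(4d)$ for $x\sim y$. For such
kernels, Delmotte's Gaussian estimates \cite{De} state that
\[
\frac1C\,n^{-d/2}e^{-C|x|^2/n}\leq\Pi^n(0,x)\leq C\,n^{-d/2}e^{-|x|^2/(Cn)},
\qquad n\geq|x|_1\vee1,
\]
with $C$ depending only on $d$. Of course $\Pi^n(0,x)=0$ for $n<|x|_1$. Now
\[
(L_c+t')^{-1}(0,x)=\sum_{n\geq0}\frac{(8d)^n}{(8d+t')^{n+1}}\,\Pi^n(0,x),
\]
and the coefficient of $\Pi^n$ lies between $C^{-1}e^{-Ct'n}$ and $Ce^{-t'n/C}$.

For the upper bound we use $t'n+|x|^2/n\geq\sqrt{t'}\,|x|+|x|^2/(2n)$, together
with
\[
\sum_{n\geq1}n^{-d/2}e^{-|x|^2/(Cn)}\leq C'(1+|x|)^{2-d}.
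\]
For the lower bound, the term $n=0$ suffices if $x=0$. If $x\neq0$, we keep the
terms $n_0\leq n\leq2n_0$, with
\[
n_0\df\Bigl\lceil3\sqrt d\,\frac{|x|^2}{1+\sqrt{t'}\,|x|}\Bigr\rceil\geq|x|_1.
\]
For these terms $t'n+|x|^2/n\leq C(1+\sqrt{t'}\,|x|)$. Since $n_0\leq C|x|^2$,
their sum is at least
\[
C^{-1}n_0^{1-d/2}\,e^{-C\sqrt{t'}|x|}\geq
C'^{-1}|x|^{2-d}\,e^{-C\sqrt{t'}|x|}.
\]
This proves the theorem.

\appendix

\section{Existence of the mass}\label{app_mass}

The following lemma is a standard consequence of the Griffiths inequalities for
rotators \cite{Du1}. We include the short proof.

\begin{lemma}\label{lem_exist}
Let $\beta\geq\beta_0$ and $h>0$. The limit (\ref{eq_mass}) exists for all
$\xi\in\R^d$ and defines a seminorm $m$. Moreover $G(x)\leq e^{-m(x)}$ for all
$x\in\Z^d$.
\end{lemma}

\begin{proof}
For two independent copies of $\mu_\Lambda$, we have $\sin\theta_x=A_x+B_x$ and
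$\sin\theta'_x=A_x-B_x$, where $A_x=\sin u_x\cos v_x$ and $B_x=\cos u_x\sin v_x$.
Therefore
\[
\sin\theta_x\sin\theta_y-\sin\theta'_x\sin\theta'_y=2(A_xB_y+B_xA_y).
\]
By (\ref{eq_griffiths}), any two products of the form
$\sin\theta_x\sin\theta_y$ are positively correlated. In addition,
$\mu(\sin\theta_0\cos^2\theta_x\sin\theta_{x+y})\geq0$, as in the proof of
Corollary \ref{cor_rw}. It follows that
\[
G(x+y)\geq\mu(\sin\theta_0\sin^2\theta_x\sin\theta_{x+y})\geq G(x)G(y).
\]
The function $-\log G$ is thus subadditive. It is also even, nonnegative and, by
Corollary \ref{cor_rw}, finite. By Fekete's lemma,
$m(x)=\lim_k-\frac1k\log G(kx)$ exists for $x\in\Z^d$ and is at most
$-\log G(x)$. It is even, homogeneous and subadditive, so it extends to a
seminorm on $\R^d$. Subadditivity also gives
$|\log G(x)-\log G(y)|\leq|x-y|_1\,|\log G(e_1)|$. This extends (\ref{eq_mass})
to rational, and then to all, vectors $\xi$.
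\end{proof}

\section{Random paths avoiding a sparse set}\label{app_paths}

Here $\HH=\{x\in\Z^d:x_1\leq0\}$, and paths are nearest-neighbor paths. A set is
\emph{$k$-connected} if any two of its points are joined by a chain of its points
whose steps have supremum norm at most $k$. We write $\overline D$ for the set of
points within supremum distance $1$ of $D$. At most $C^n$ of the $2$-connected
sets with $n$ points contain a given point.

We rely on two known results. The first is the existence of unpredictable walks
\cite[Theorem 1.4]{BPP}: there is an integer-valued process $(S_n)_{n\geq0}$,
with $S_0=0$ and steps $\pm1$, such that for all $n\geq0$, $k\geq1$ and $i\in\Z$,
\begin{equation}
\mathrm P(S_{n+k}=i\mid S_0,\dots,S_n)\leq Ck^{-3/4}.\label{eq_BPP}
\end{equation}
The second is due to Kesten \cite[Lemma 2.23]{Ke}; see also \cite{Ti}. If
$K\subset\Z^d$ is finite and $1$-connected, then the set $\partial K$ of those
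points of $\overline K\setminus K$ which can be joined to infinity by a path
avoiding $K$ is connected for the nearest-neighbor adjacency.

\begin{proposition}\label{pro_paths}
There exist $p_0,t_0>0$ and $C$, depending only on $d$, with the following
property. Let $0\in V\Subset\Z^d$. Let $\mathcal B$ be a random finite subset of
$\HH$ whose law $\nu$ satisfies, for some $p\leq p_0$,
\begin{equation}
\nu(S\subset\mathcal B)\leq p^{|S|}\qquad\text{for all }S\Subset\HH.
\label{eq_sparse}
\end{equation}
Then there is an event $\mathcal G$ with $\nu(\mathcal G^c)\leq Cp$, and on
$\mathcal G$ a probability measure $\mathsf P_{\mathcal B}$ on self-avoiding
paths in $\HH\setminus\mathcal B$, started at $0$ and stopped when they leave
$V$, such that
\[
\nu\bigl(\ind(\mathcal G)\,\mathsf E_{\mathcal B}^{\otimes2}[e^{t_0N}]\bigr)\leq2.
\]
Here $N$ is the number of vertices common to the two paths.
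\end{proposition}

\begin{proof}
We start from paths which ignore $\mathcal B$, lead them around $\mathcal B$ in
the manner of \cite{AP}, and then count the intersections created by the detours.

\medskip\noindent\emph{The initial paths.} Let $S,\widetilde S$ be independent
copies of the process in (\ref{eq_BPP}), and put
$\Gamma_n=-ne_1+S_ne_2+\widetilde S_ne_3$. Joining consecutive points by three
steps, in the directions $1,2,3$, we get an infinite path $\omega\subset\HH$. Let
$\Gamma',\omega'$ be an independent copy, and
\[
\mathcal A\df\sum_{x\in\omega,\;x'\in\omega'}e^{-|x-x'|_\infty}.
\]
We claim that $\mathrm E[e^{t_1\mathcal A}]\leq2$ for some $t_1=t_1(d)>0$.

Indeed, $\mathcal A\leq C\sum_nU(\Gamma_n)$, where
$U(x)=\sum_{n'}e^{-|x-\Gamma'_{n'}|_\infty}$. The sum of $U$ over any hyperplane
$\{x_1=\mathrm{const}\}$ is at most $C$. Given $\Gamma'$ and
$\Gamma_0,\dots,\Gamma_n$, the point $\Gamma_{n+k}$ lies in such a hyperplane,
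and takes each value with probability at most $Ck^{-3/2}$. The conditional
expectation of $\sum_{k\geq0}U(\Gamma_{n+k})$ is therefore bounded by a constant
$C_1$. Ordering the times and conditioning successively, we get
$\mathrm E[(\sum_nU(\Gamma_n))^l]\leq l!\,C_1^l$ for all $l$, and the claim
follows.

\medskip\noindent\emph{The detours.} Let $r(x)=(1-x_1,x_2,\dots,x_d)$. Let
$\pi:\Z^d\to\HH$ be the identity on $\HH$, and equal to $r$ elsewhere. Put
$\widetilde{\mathcal B}=\mathcal B\cup r\mathcal B$. We define $\mathcal G$ as
the event that no $1$-connected component of $\widetilde{\mathcal B}$ contains
$0$ or separates it from infinity. A component $K$ which does so meets both
half-lines $\{\pm ie_2:i\geq0\}$. Then $\pi K$ is a $1$-connected subset of
$\mathcal B$ containing a point $ie_2$ with $0\leq i<|\pi K|$. By
(\ref{eq_sparse}), $\nu(\mathcal G^c)\leq\sum_{n\geq1}n(Cp)^n\leq C'p$.

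Suppose that $\mathcal G$ occurs, and follow $\omega$ until it is about to enter
a component $K$ of $\widetilde{\mathcal B}$. The current point is joined to $0$
outside $K$, so it belongs to $\partial K$. The point of $\omega$ which follows
its last visit to $K$ belongs to $\partial K$ as well. We connect these two
points inside $\partial K$, which is disjoint from $\widetilde{\mathcal B}$, and
continue in the same way. After finitely many detours we have a path from $0$ to
infinity avoiding $\widetilde{\mathcal B}$. We apply $\pi$ to it, stop it when it
leaves $V$, and erase its loops. The result is a self-avoiding path in
$\HH\setminus\mathcal B$ with
\begin{equation}
\widehat\omega\subset\omega\cup\bigcup\bigl\{\overline D:\ D\text{ a
$2$-connected component of $\mathcal B$ which meets }\omega\bigr\}.
\label{eq_detour}
\end{equation}
To be definite, let $\widehat\omega$ be the first path with these properties in
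some fixed order, and let $\mathsf P_{\mathcal B}$ be its law given $\mathcal B$.

\medskip\noindent\emph{The intersections.} Fix $\omega$ and $\omega'$. Let
$\mathcal D$ be the collection of all finite $2$-connected sets $D\subset\HH$
such that $\overline D$ meets both paths. Let $\mathcal D_{\mathcal B}$ consist
of those which are $2$-connected components of $\mathcal B$. For distinct
components, the sets $\overline D$ are disjoint. So by (\ref{eq_detour}), a
vertex common to $\widehat\omega$ and $\widehat\omega'$ lies in
$\omega\cap\omega'$, or in $\overline D$ for some $D\in\mathcal D_{\mathcal B}$.
Hence
\[
N\leq\mathcal A+3^d\sum_{D\in\mathcal D_{\mathcal B}}|D|.
\]
Now $\mathcal D_{\mathcal B}$ is a family of disjoint members of $\mathcal D$
contained in $\mathcal B$. Summing (\ref{eq_sparse}) over all finite families of
disjoint members of $\mathcal D$, we get
\[
\nu\Bigl(\exp\Bigl[3^d\sum_{D\in\mathcal D_{\mathcal B}}|D|\Bigr]\Bigr)\leq
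\prod_{D\in\mathcal D}\Bigl(1+\bigl(e^{3^d}p\bigr)^{|D|}\Bigr)\leq
\exp\Bigl[\sum_{D\in\mathcal D}\bigl(e^{3^d}p\bigr)^{|D|}\Bigr].
\]
If $x,x'\in\overline D$, then $|D|\geq1\vee\frac12|x-x'|_\infty$. The last sum is
therefore at most
\[
\sum_{x\in\omega,\;x'\in\omega'}\ \sum_{n\geq1\vee\frac12|x-x'|_\infty}(Cp)^n
\leq\frac{t_1}2\,\mathcal A,
\]
provided $p_0$ is small enough. With $t_0=1\wedge(t_1/2)$, we conclude that
$\nu(\ind(\mathcal G)e^{t_0N})\leq e^{t_1\mathcal A}$. It remains to average over
$\omega$ and $\omega'$.
\end{proof}

\end{document}
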